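\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\numberwithin{equation}{section}

\title[Effective resistance and Arakelov invariants]{Effective resistance and the Arakelov invariants of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g\geq2$. We prove that the Zhang--Kawazumi invariant of $X$ and the normalized Faltings delta invariant of $X$ are both comparable to
$g+\sum 1/\ell(\gamma)+\sum 1/\lambda_j$,
where the sums run over the short geodesics and the small positive eigenvalues of the hyperbolic metric. The constants are absolute and effective. It follows that the admissible self-intersection of the dualizing sheaf of a curve over a number field is comparable to its Faltings height, again with absolute effective constants. This gives an effective uniform Bogomolov theorem whose height threshold has the optimal order in both the genus and the Faltings height.

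The main step shows that suitable holomorphic differentials are concentrated with respect to the effective resistance of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq2$. Faltings' invariant $\delta(X)$ \cite{Fal} and the Zhang--Kawazumi invariant $\varphi(X)$ \cite{Kaw,Z10} occur as archimedean terms in the arithmetic intersection theory of curves. Their behavior along a degenerating family of fixed genus is known (see \cite{dJ19,W21}). We determine their size at every point of moduli space, with constants that do not depend on the genus.

\vspace{5pt}
{\em The size of the invariants. } Give $X$ its hyperbolic metric, and let $0=\lambda_0<\lambda_1\leq\cdots$ be the eigenvalues of the Laplacian. Set
$$
L(X)=\sum_{\ell(\gamma)\leq1}\frac1{\ell(\gamma)},\qquad
S(X)=\sum_{0<\lambda_j\leq1/4}\frac1{\lambda_j},\qquad
\Xi(X)=g+L(X)+S(X),
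$$
where $\gamma$ runs over the unoriented simple closed geodesics. We normalize Faltings' invariant by $\delta^+(X)=\delta(X)+2g\log(2\pi^4)$.

\begin{thm}\label{thm:main}
There are effectively computable absolute constants $c,C>0$ such that every compact Riemann surface $X$ of genus $g\geq2$ satisfies
$$
c\,\Xi(X)\leq 2\varphi(X)\leq\delta^+(X)\leq C\,\Xi(X).
$$
In particular, $\varphi(X)\geq (c/2C)\,\delta^+(X)$.
\end{thm}

The middle inequality is due to Wilms \cite{W17}, and we prove the other two. The last assertion is the archimedean counterpart of a theorem of Cinkir \cite{Cin}, conjectured by Zhang \cite{Z10}, which bounds the $\varphi$-invariant of a polarized metrized graph from below by its total length.

Wilms \cite{W21} proved that
$$
\varphi(X)\geq\tfrac{(g-1)^2}{23g^2+11g+2}\max\big(\delta(X)+c_1(g),\,c_2(g)\big)
$$
for some $c_1(g)\in\mathbb R$ and $c_2(g)>0$. These two constants come from a compactness argument, which says nothing about their size. Jorgenson and Kramer \cite{JK09,JK14} gave effective upper bounds for $\delta$ in terms of the genus, the systole and $\lambda_1$. Yu, Yuan and Zhou \cite[\S1.6]{YYZ} proved the two-sided estimate
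\begin{equation}\label{eq:YYZ}
10^{-7}g^{-5/3}\max(1,\sys(X)^{-1})\leq\varphi(X)\leq10^6g^5\max(1,\sys(X)^{-1}).
\end{equation}
More recently, Wilms \cite{W26} found an explicit lower bound for $\varphi$ in terms of $g$ alone, which gives a genus-independent constant in the Bogomolov conjecture. We therefore claim no novelty for the term $g$ in our lower bound. The new points are the terms $L$ and $S$, and the matching upper bound.

Theorem \ref{thm:main} becomes completely explicit when $X$ has a pants decomposition with bounded cuffs. Regard the dual graph as an electrical network in which the edge $e$ has conductance $\ell_e$, the length of its cuff. Let $R(u,v)$ be the effective resistance between the vertices $u$ and $v$.

\begin{cor}\label{cor:pants}
If all cuffs have length at most $b_0$, then, up to factors depending only on $b_0$,
$$
\varphi(X)\asymp\delta^+(X)\asymp\sum_e\frac1{\ell_e}+\frac1g\sum_{u,v}R(u,v).
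$$
\end{cor}

We also obtain the correct powers of $g$ in an estimate of the type \eqref{eq:YYZ}.

\begin{cor}\label{cor:sys}
With absolute constants,
$$
c\,\big(g+\sys(X)^{-1}\big)\leq\varphi(X)\leq C\,g^2\max(1,\sys(X)^{-1}),
$$
and the same holds for $\delta^+$. The upper bound is attained up to an absolute factor for every $g\geq2$ and every value of the systole in $(0,1]$.
\end{cor}

\vspace{5pt}
{\em The Bogomolov conjecture. } Let $\cC$ be a smooth projective curve of genus $g\geq2$ over $\overline{\mathbb Q}$. Let $\omega^2(\cC)$ be the self-intersection of Zhang's admissible dualizing sheaf \cite{Z93}, divided by the degree of the field of definition. Let $h_{\Fal}(\cC)$ be the stable Faltings height, for the norm $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$ on differentials, and set
$$
h^+(\cC)=h_{\Fal}(\cC)+\tfrac g2\log(2\pi^2).
$$
Lower bounds for $\omega^2$ in terms of the Faltings height were proved by Wilms \cite{W21} and by Yuan \cite{Yuan}. Both involve ineffective constants that depend on $g$. We remove this dependence.

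\begin{thm}\label{thm:height}
There is an effectively computable absolute constant $c>0$ such that every curve $\cC$ of genus $g\geq2$ over $\overline{\mathbb Q}$ satisfies
$$
c\,\max\big(h^+(\cC),g\big)\leq\omega^2(\cC)\leq12\,h^+(\cC).
$$
\end{thm}

The upper bound is known \cite{Yuan}. It shows that the lower bound has the right order for every curve.

The uniform Bogomolov theorem of Dimitrov--Gao--Habegger \cite{DGH}, K\"uhne \cite{Kuh} and Yuan \cite{Yuan} bounds, in terms of $g$, the number of points of height at most $c(g)\max(h_{\Fal},1)$. Looper, Silverman and Wilms \cite{LSW} gave an explicit version over function fields. Over number fields, \cite{YYZ} gives an explicit version whose threshold is expressed through $\omega^2$. Combining the latter with Theorem \ref{thm:height} restores the Faltings height. We write $\hat h$ for the N\'eron--Tate height of the theta divisor.

\begin{cor}\label{cor:bog}
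There is an effectively computable absolute constant $c>0$ such that, for every $\cC$ as above and every divisor $\alpha$ of degree one on $\cC$,
$$
\#\Big\{P\in\cC(\overline{\mathbb Q}):\hat h(P-\alpha)\leq c\max\Big(\frac{h^+(\cC)}g,1\Big)\Big\}\leq6.5\cdot10^{11}g^{17/3}.
$$
\end{cor}

The order of this threshold cannot be improved. If $(2g-2)\alpha$ is canonical, then by \cite{Z93} infinitely many points satisfy $\hat h(P-\alpha)\leq C\omega^2/g\leq12C\,h^+/g$. We have not computed numerical values for our absolute constants.

We now describe the proof of Theorem \ref{thm:main}. The upper bound starts from the hyperbolic formula for $\delta$ in \cite{JK09}. What has to be added is a gradient estimate for the regular part of Green's function that is independent of the genus and of the spectral gap.

For the lower bound we view $X$ as an electrical network, as in the theory of metrized graphs \cite{Z93,Cin} and in the study of small eigenvalues \cite{DR,Bur}. The sum $S(X)$ is bounded by $g$ times the mean effective resistance between two points chosen according to area. This mean is in turn controlled by the mean with respect to the Arakelov measure (Lemma \ref{lem:means}). We then select discs and collars that carry a definite amount of Arakelov measure, and attach a holomorphic differential to each of them. Localization to discs and collars is also used in \cite{YYZ}. Our main observation is that each of these differentials keeps most of its mass within bounded resistance of its disc or collar, measured in units of the local modulus (Proposition \ref{prop:conc}). Bessel's inequality then bounds the sum of the resistances by $\varphi(X)$.

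\vspace{5pt}
{\em Organization of the paper. } Section \ref{sec:pot} contains the estimates for potentials. The upper bound in Theorem \ref{thm:main} is proved in Section \ref{sec:upper}. In Section \ref{sec:diff} we construct the differentials and prove that they concentrate, and in Section \ref{sec:lower} we deduce the lower bound. Theorem \ref{thm:height} and Corollary \ref{cor:bog} are proved in Section \ref{sec:height}, and Corollaries \ref{cor:pants} and \ref{cor:sys} in Section \ref{sec:app}.

\section{Collars and potentials}\label{sec:pot}

The letters $c,C$ denote positive absolute constants which may change from line to line. No compactness argument is used, so all of them are effective.

Write $X=\Gamma\backslash\mathbb H$. Let $dA$ be the hyperbolic area, $A=4\pi(g-1)$ and $\nu=dA/A$. The Laplacian $\Delta$ is nonnegative, and $D(f)=\int|\nabla f|^2dA$. The {\it energy} of a real measure $\sigma$ of total mass zero is
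$$
E(\sigma)=\sup_f\frac{(\int f\,d\sigma)^2}{D(f)}.
$$
If $\Delta f=\sigma$, then $E(\sigma)=D(f)=\int f\,d\sigma$. For a $(1,0)$-form $\omega$ we write $|\omega|^2$ for the measure $\frac i2\omega\wedge\bar\omega$. The {\it Arakelov measure} is $\mu=\frac1g\sum_j|\omega_j|^2$, where $\omega_1,\dots,\omega_g$ is an orthonormal basis of the space $\cH$ of holomorphic differentials.

Let $\iota(x)$ be the minimum of $1$ and the injectivity radius at $x$. It is a $1$-Lipschitz function. Let $d_\iota$ be the length metric obtained by dividing the hyperbolic line element by $\iota$. A {\it disc coordinate} at $x$ is a coordinate $z$ with $z(x)=0$ in which the metric is $2|dz|/(1-|z|^2)$.

We use the collar theorem in the following form \cite[Chapter 4]{Buser}. There are at most $3g-3$ simple closed geodesics $\gamma$ with $\ell(\gamma)\leq1$. Their standard collars are disjoint, and $\iota\geq c$ outside them. The collar of $\gamma$ is conformally a cylinder $(0,\Lambda_\gamma)\times\mathbb R/\mathbb Z$ with coordinate $z=s+i\theta$, where $2/\ell(\gamma)\leq\Lambda_\gamma\leq\pi/\ell(\gamma)$. On it the hyperbolic metric is $\varrho(s)|dz|$ with
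\begin{equation}\label{eq:collar}
\iota\asymp\varrho(s)\asymp\frac1{1+\min(s,\Lambda_\gamma-s)}.
\end{equation}
Consequently
\begin{equation}\label{eq:W}
W:=\int_X\iota^{-2}dA\leq C\big(g+L(X)\big),\qquad\int_X\log\frac1\iota\,d\nu\leq C.
\end{equation}

Let $G$ be Green's function, so that $\Delta G(\cdot,y)=\delta_y-\nu$ and $\int G(\cdot,y)\,d\nu=0$. The function
$$
H(x,y)=G(x,y)+\frac1{2\pi}\log\tanh\frac{d(x,y)}2
$$
is smooth and symmetric near the diagonal. Put $F(x)=H(x,x)$. If $k_t$ is the heat kernel of $\mathbb H$, then
\begin{equation}\label{eq:Fheat}
F(x)=\int_0^\infty\Big(\sum_{\gamma\in\Gamma\setminus\{1\}}k_t(d(x,\gamma x))-\frac1A\Big)dt.
\end{equation}
The Bergman kernel of $X$ is $-4\partial_z\partial_{\bar w}G$. Restricting it to the diagonal gives the identity of Jorgenson and Kramer \cite{JK06,JK09}
\begin{equation}\label{eq:munu}
\mu-\nu=\frac1{2g}\,\Delta F\,dA.
\end{equation}

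Let $\rho_x$ be the uniform probability measure on the circle of radius $\iota(x)/8$ about $x$. Call a probability measure $\sigma$ {\it regular} if $\sigma(B(w,t))\leq C_0t/\iota(w)$ for all $w\in X$ and $t>0$. We fix the absolute constant $C_0$ so that every $\rho_x$ is regular, and so is the uniform measure on every circle $\{s=\mathrm{const}\}$ of a collar with $1\leq s\leq\Lambda_\gamma-1$. For regular $\sigma$ let $f_\sigma=\int G(\cdot,w)\,d\sigma(w)$, and write $f_x$ for $f_{\rho_x}$.

\begin{lem}\label{lem:osc}
For every regular $\sigma$ and all $x,y\in X$,
\begin{enumerate}
\item[(i)] $|f_\sigma(x)-f_\sigma(y)|\leq C(1+d_\iota(x,y))$;
\item[(ii)] $|\nabla F(x)|\leq C/\iota(x)$;
\item[(iii)] $E(\rho_x-\nu)=F(x)+\frac1{2\pi}\log\frac1{\iota(x)}+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In a disc coordinate at $x$, let $U=\{|z|<R\}$ and $U'=\{|z|<R'\}$ be the balls of radii $\iota(x)/2$ and $\iota(x)/4$. Then $R/R'\geq3/2$. On $U$ write $f_\sigma=p+h$, where
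$$
p(z)=-\frac1{2\pi}\int_U\log\frac{|z-w|}R\,d\sigma(w)-\frac1A\log(1-|z|^2).
$$
The function $h$ is harmonic, and $\|p\|_\infty\leq C$ because $\sigma$ is regular.

Put $a=\inf_{U'}h+\|p\|_\infty$ and $b=\sup_{U'}h-\|p\|_\infty$, and suppose that $b>a$. The truncation $f^\flat=\min(\max(f_\sigma,a),b)$ satisfies
$$
D(f^\flat)=\int f^\flat\,d(\sigma-\nu)\leq b-a.
$$
By the maximum principle for $h$, the function $f^\flat$ takes both values $a$ and $b$ on every circle $|z|=t$ with $R'<t<R$. Hence $D(f^\flat)\geq c(b-a)^2$, and so $b-a\leq C$. Thus $h$ and $f_\sigma$ have bounded oscillation on $U'$. Covering a path from $x$ to $y$ by such balls proves (i).

Now take $\sigma=\rho_x$, which is carried by a circle $|z|=R_0$ with $R_0\asymp\iota(x)$. The function $h_x(z)=H(z,x)+\frac1A\log(1-|z|^2)$ is harmonic on $U$. The mean value property in the second variable of $G$ gives
$$
f_x(z)=-\frac1{2\pi}\log\max(|z|,R_0)-\frac1A\log\big((1-|z|^2)(1-R_0^2)\big)+h_x(z).
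$$
Integrating against $\rho_x$ proves (iii). The formula also shows that $h-h_x$ is constant, so $|\nabla h_x(0)|\leq C/\iota(x)$. Since $H$ is symmetric, $\nabla F(x)=2\nabla h_x(0)$, which proves (ii).
\end{proof}

Define the {\it effective resistance} between $x$ and $y$ by
$$
r(x,y)=E(\rho_x-\rho_y).
$$
Its square root is a pseudo-metric. If $\sigma,\sigma'$ are regular and are carried by a set of $d_\iota$-diameter $T$, then Lemma \ref{lem:osc}(i) gives
\begin{equation}\label{eq:rdist}
E(\sigma-\sigma')=\int(f_\sigma-f_{\sigma'})\,d(\sigma-\sigma')\leq C(1+T).
\end{equation}
In particular $r(x,y)\leq C(1+d_\iota(x,y))$.

Let $\Theta(t)=\sum_{j\geq0}e^{-\lambda_jt}$ and $\Theta^h(t)=\Theta(t)-Ak_t(0)\geq0$. By \eqref{eq:Fheat}, the mean $\bar F=\int F\,d\nu$ satisfies
\begin{equation}\label{eq:Fbar}
A\bar F=\int_0^\infty(\Theta^h(t)-1)\,dt.
\end{equation}

\begin{lem}\label{lem:means}
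For $y\in X$ put $Q(y)=\int_Xr(x,y)\,dA(x)$. Then
$$
S(X)\leq C\big(Q(y)+g\big)\qquad\text{and}\qquad g\int_Xr(x,y)\,d\mu(x)\geq\frac3{16\pi}Q(y)-Cg.
$$
\end{lem}

\begin{proof}
The integral $\int_1^\infty k_t(0)\,dt$ is finite, so \eqref{eq:Fbar} gives
\begin{equation}\label{eq:FS}
A\bar F\geq e^{-1/4}S(X)-Cg.
\end{equation}
In particular $\bar F\geq-C$. Put $e_y=E(\rho_y-\nu)$. We have $r(x,y)=E(\rho_x-\nu)-2\int f_y\,d\rho_x+e_y$, and so Lemma \ref{lem:osc} gives
$$
r(x,y)=F(x)+\frac1{2\pi}\log\frac1{\iota(x)}-2f_y(x)+e_y+O(1).
$$
Integrating against $\nu$ and using \eqref{eq:W}, we find $Q(y)/A=\bar F+e_y+O(1)$. Together with \eqref{eq:FS}, this proves the first inequality.

Let $n^2=E(\mu-\nu)$. By \eqref{eq:munu} we have $\int F\,d\mu=\bar F+2gn^2$. By Cauchy--Schwarz, $|\int f_y\,d\mu|\leq n\sqrt{e_y}$. Since the logarithmic term is nonnegative,
$$
\int r(x,y)\,d\mu(x)\geq\bar F+2gn^2-2n\sqrt{e_y}+e_y-C\geq\bar F+\Big(1-\frac1{2g}\Big)e_y-C.
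$$
As $g\geq2$ and $\bar F\geq-C$, the right side is at least $\frac34Q(y)/A-C$. Multiply by $g$ and use $g/A\geq1/(4\pi)$.
\end{proof}

\section{The upper bound for Faltings' invariant}\label{sec:upper}

Let $Z$ be the Selberg zeta function of $X$, and let $c_X=\lim_{s\to1}\big(Z'(s)/Z(s)-1/(s-1)\big)$. Jorgenson and Kramer \cite[Theorem 3.8]{JK09} proved that
\begin{equation}\label{eq:JK}
\delta(X)=2\pi\Big(1-\frac1g\Big)D(F)-6\log Z'(1)+2c_X+a_g,
\end{equation}
where $a_g$ is an explicit function of $g$ with $|a_g|\leq Cg$.

\begin{prop}\label{prop:upper}
We have $\delta^+(X)\leq C\,\Xi(X)$.
\end{prop}

\begin{proof}
Lemma \ref{lem:osc}(ii) gives $D(F)\leq CW$. For the other terms we use McKean's formula \cite{McK}
$$
\frac1{2s-1}\frac{Z'(s)}{Z(s)}=\int_0^\infty\Theta^h(t)e^{-s(s-1)t}dt\qquad(s>1).
$$
Letting $s\to1$ in this formula and in its integrated form yields
$$
c_X=1+\int_0^\infty(\Theta^h-1)\,dt,\qquad
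-\log Z'(1)=\int_0^1\Theta^h\frac{dt}t+\int_1^\infty(\Theta^h-1)\frac{dt}t-\gamma_E,
$$
where $\gamma_E$ is Euler's constant. Since $0\leq\Theta^h\leq\Theta$ and $\Theta\geq1$, both quantities are at most
\begin{equation}\label{eq:two}
1+\int_0^1\Theta^h\frac{dt}t+\int_1^\infty(\Theta-1)\,dt.
\end{equation}

Let $N_x(u)$ be the number of $\gamma\in\Gamma\setminus\{1\}$ with $d(x,\gamma x)\leq u$. It vanishes for $u<2\iota(x)$. For $u\leq1$ the elements counted lie in a cyclic group, and
$$
\sinh\tfrac12d(x,\gamma^nx)\geq|n|\sinh\tfrac12d(x,\gamma x).
$$
Hence $N_x(u)\leq Cu/\iota(x)$. For $u\geq1$, covering a ball of radius $u$ by $Ce^u$ balls of radius $1/2$ gives $N_x(u)\leq Ce^u/\iota(x)$.

The heat kernel satisfies $k_t(d)\leq Ct^{-1}e^{-d^2/8t}$ for $t\leq1$ (see \cite[\S7.4]{Buser}). Therefore $\int_0^1k_t(d)\,dt/t\leq Cd^{-2}e^{-d^2/8}$. We sum over $\gamma$, using dyadic ranges of $d(x,\gamma x)$ below $1$ and unit ranges above $1$, and obtain
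$$
\sum_{\gamma\neq1}\int_0^1k_t(d(x,\gamma x))\frac{dt}t\leq\frac C{\iota(x)^2}.
$$
So the first integral in \eqref{eq:two} is at most $CW$. The same count gives $\Theta(1)\leq CW$, and hence
$$
\int_1^\infty(\Theta-1)\,dt=\sum_{j\geq1}\frac{e^{-\lambda_j}}{\lambda_j}\leq S(X)+4\Theta(1)\leq S(X)+CW.
$$
The proposition follows from \eqref{eq:JK} and \eqref{eq:W}.
\end{proof}

\section{Concentration of holomorphic differentials}\label{sec:diff}

Let $P$ be the orthogonal projection from square integrable $(1,0)$-forms onto $\cH$. For a bounded real function $f$, define Hermitian operators on $\cH$ by
$$
T_f\omega=P(f\omega),\qquad T_f^0=T_f-\Big(\int f\,d\mu\Big)I.
$$
Zhang's spectral formula for $\varphi$ \cite[\S2.5]{Z10} can be written as
\begin{equation}\label{eq:zhang}
\varphi(X)=4\pi\sum_n\|T^0_{u_n}\|_{\HS}^2.
\end{equation}
Here $(u_n)$ is a $D$-orthonormal basis of real functions modulo constants, and $\HS$ denotes the Hilbert--Schmidt norm. Zhang uses the eigenfunctions of the Laplacian associated with $\mu$. The sum is the squared Hilbert--Schmidt norm of the map $f\mapsto T_f^0$, so it does not depend on the basis.

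We use \eqref{eq:zhang} in two ways. First, if $v_1,v_2,\dots$ are nonconstant Lipschitz functions that are nonzero on disjoint sets, then
\begin{equation}\label{eq:B1}
\sum_i\frac{\|T^0_{v_i}\|_{\HS}^2}{D(v_i)}\leq\frac{\varphi(X)}{4\pi}.
\end{equation}
Second, let $a_1,a_2,\dots$ be orthonormal $(1,0)$-forms with $m_i=\|Pa_i\|^2>0$. Let $\beta_i$ be the probability measure $|Pa_i|^2/m_i$. The numbers $m_i\int f\,d(\beta_i-\mu)=\langle T_f^0Pa_i,a_i\rangle$ are diagonal entries of $T_f^0P$, so the sum of their squares is at most $\|T_f^0\|_{\HS}^2$. Summing over $f=u_n$ gives
\begin{equation}\label{eq:B2}
\sum_im_i^2\,E(\beta_i-\mu)\leq\frac{\varphi(X)}{4\pi}.
\end{equation}

We now choose the forms $a_i$. Fix $0<\eta\leq1/40$. Its value, an absolute constant, will be chosen in Section \ref{sec:lower}. Until then, constants that may depend on $\eta$ are written $c_\eta,C_\eta$. Fix $N\geq1$ with $3e^{-4\pi N}\leq\eta/4$.

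\vspace{5pt}
{\em Cylinders. } For each $\gamma$ with $\ell(\gamma)\leq1$ and $\Lambda_\gamma\geq2N+1$, put
$$
Y_\gamma=[N,\Lambda_\gamma-N]\times\mathbb R/\mathbb Z,\quad M_\gamma=\Lambda_\gamma-2N,\quad a_\gamma=M_\gamma^{-1/2}1_{Y_\gamma}dz,\quad m_\gamma=\|Pa_\gamma\|^2.
$$
We call $Y_\gamma$ {\it heavy} if $m_\gamma>\eta$, and {\it light} otherwise.

Let $0\leq f\leq1$ vanish outside $Y_\gamma$ and depend only on $s$, and let $\bar f$ be its mean over $[N,\Lambda_\gamma-N]$. On the collar, expand $\omega\in\cH$ as $\sum_nc_ne^{2\pi nz}dz$. The terms are orthogonal for the weight $f$. The term $n=0$ contributes $\bar f\,|\langle\omega,a_\gamma\rangle|^2$ to $\langle T_f\omega,\omega\rangle$. Every other term contributes a nonnegative form of rank one, which is at most $e^{-4\pi|n|N}\|\omega\|^2$. Thus
\begin{equation}\label{eq:rankone}
T_f=T'+T'',\qquad T'\text{ has rank at most one},\quad\tr T'=\bar fm_\gamma,\quad T''\geq0,\quad\tr T''\leq\eta/4.
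\end{equation}
Taking $f=1_{Y_\gamma}$ gives
\begin{equation}\label{eq:massY}
g\mu(Y_\gamma)\leq m_\gamma+\eta/4.
\end{equation}

\vspace{5pt}
{\em Discs. } Let $X_0$ be the complement of all the cylinders $Y_\gamma$. By \eqref{eq:collar} there is $\iota_0>0$, depending only on $\eta$, such that $\iota\geq\iota_0$ on $X_0$. Write $g\mu=K\,dA$. The mean value inequality gives $K\leq C\iota^{-2}$. Put $\Omega=\{x\in X_0:K(x)>\eta\}$.

Choose a maximal set of points $x_i\in\Omega$ at mutual distances at least $\iota_0/2$. The discs $Y_i=B(x_i,\iota_0/4)$ are embedded and disjoint, and the discs $Y_i^+=B(x_i,\iota_0/2)$ cover $\Omega$. In a disc coordinate at $x_i$ we have $Y_i=\{|z|<R\}$ with $R=\tanh(\iota_0/8)$. Put
$$
M_i=1,\qquad a_i=(\pi R^2)^{-1/2}1_{Y_i}dz,\qquad m_i=\|Pa_i\|^2=4\pi R^2K(x_i).
$$

\vspace{5pt}
A {\it site} is a heavy cylinder or one of the discs $Y_i$. For a heavy cylinder we set $Y_\gamma^+=Y_\gamma$ and choose any base point $x_\gamma\in Y_\gamma$. Every site $p$ then has data $Y_p\subset Y_p^+$, $x_p$, $M_p$, $a_p$, $m_p$ and $\beta_p=|Pa_p|^2/m_p$, and
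\begin{equation}\label{eq:site}
m_p\geq c_\eta,\qquad g\mu(Y_p^+)\leq C_\eta,\qquad\operatorname{diam}_{d_\iota}Y_p^+\leq CM_p.
\end{equation}

\begin{lem}\label{lem:local}
There is at least one site, and
$$
g+\sum_p\big(M_p+E(\beta_p-\mu)\big)\leq C_\eta\,\varphi(X).
$$
\end{lem}

\begin{proof}
Applying \eqref{eq:B2} separately to the cylinders and to the discs bounds $\sum_pE(\beta_p-\mu)$.

Let $t_1\geq t_2$ be the two largest eigenvalues of $T_f$. Then $\|T_f^0\|_{\HS}\geq(t_1-t_2)/2$. On a heavy cylinder, let $f$ be the tent function of $s$ that vanishes at both ends and equals $1$ in the middle. Then $D(f)=4/M_p$, and \eqref{eq:rankone} gives $t_1\geq\eta/2$ and $t_2\leq\eta/4$.

On a disc, let $0\leq f\leq1$ equal $1$ for $|z|\leq\tau$ and $0$ for $|z|\geq2\tau$, with $D(f)\leq C$, where $\tau<R/2$. The mean value inequality gives $t_1\geq4\pi\tau^2K(x_p)\geq4\pi\tau^2\eta$. A unit form that vanishes at $x_p$ has mass at most $(2\tau/R)^4$ in $\{|z|\leq2\tau\}$, so $t_2\leq(2\tau/R)^4$. For a small $\tau$ depending only on $\eta$, we get $t_1-t_2\geq c_\eta$.

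In both cases $\|T_f^0\|_{\HS}^2/D(f)\geq c_\eta M_p$. Applying \eqref{eq:B1} to each of the two families bounds $\sum_pM_p$.

Finally, by \eqref{eq:massY}, the set $X_0\setminus\Omega$ and the light cylinders have total $g\mu$-mass at most $\eta A+\frac54\eta(3g-3)\leq g/2$. The rest of $X$ is covered by the sets $Y_p^+$. By \eqref{eq:site} there are at least $c_\eta g$ sites, and each has $M_p\geq1$.
\end{proof}

The next proposition is the main step.

\begin{prop}\label{prop:conc}
For any two sites $p$ and $q$,
$$
r(x_p,x_q)\leq C_\eta\big(E(\beta_p-\beta_q)+M_p+M_q\big).
$$
\end{prop}

\begin{proof}
Let $f=f_{x_p}-f_{x_q}$ and $r_0=r(x_p,x_q)$. Then $f$ is Lipschitz, $\Delta f=\rho_{x_p}-\rho_{x_q}$ and $D(f)=r_0$. Put $u=\max f-f$. The function $f$ is subharmonic off the support of $\rho_{x_p}$, so it attains its maximum on that support. By Lemma \ref{lem:osc}(i) and \eqref{eq:site}, there is an absolute constant $b\geq1$ with $u\leq bM_p$ on $Y_p$.

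For $t\geq1$ let $\psi=\max(t-u,0)$ and $\chi=\min(1,2\psi/t)$. Thus $\chi=1$ where $u\leq t/2$, and $\chi=0$ where $u\geq t$. The gradient of $\chi$ vanishes almost everywhere outside $Z_t=\{t/2<u<t\}$. We claim that
\begin{equation}\label{eq:hankel}
\|(I-P)(\chi\omega)\|^2\leq C\int_{Z_t}|\omega|^2\qquad\text{for all }\omega\in\cH.
\end{equation}

Let $w$ be a smooth complex function with $\int w\,d\rho_{x_p}=0$. The circle carrying $\rho_{x_p}$ bounds an embedded disc, and the trace inequality on that disc gives $\int|w|^2d\rho_{x_p}\leq CD(w)$. Put $J=\int|w|^2|\nabla\psi|^2dA$. Since $\nabla\psi=\nabla f$ on $\{\psi>0\}$ and $0\leq\psi\leq t$,
\begin{align*}
J&=\int\nabla f\cdot\nabla(\psi|w|^2)\,dA-\int\psi\,\nabla\psi\cdot\nabla|w|^2\,dA\\
&\leq t\int|w|^2d\rho_{x_p}+2t\,J^{1/2}D(w)^{1/2}.
\end{align*}
It follows that $J\leq Ct^2D(w)$, and hence $\int|w|^2|\nabla\chi|^2dA\leq CD(w)$. By Stokes' theorem and Cauchy--Schwarz,
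$$
|\langle\chi\omega,\partial w\rangle|=\frac12\Big|\int\bar w\,d\chi\wedge\omega\Big|\leq C\,D(w)^{1/2}\Big(\int_{Z_t}|\omega|^2\Big)^{1/2}.
$$
The forms $\partial w$ are dense in the orthogonal complement of $\cH$, and $\|\partial w\|^2=D(w)/4$. This proves \eqref{eq:hankel}.

Now take $t\geq2bM_p$, so that $\chi=1$ on $Y_p$, and let $\omega=Pa_p/\sqrt{m_p}$. Then $|\omega|^2=\beta_p$ and
$$
\sqrt{m_p}=\langle\omega,a_p\rangle=\langle\chi\omega,a_p\rangle=\sqrt{m_p}\int\chi\,d\beta_p+\langle(I-P)(\chi\omega),a_p\rangle.
$$
By \eqref{eq:hankel} and \eqref{eq:site},
$$
1-\int\chi\,d\beta_p\leq C_\eta\,\beta_p(Z_t)^{1/2}.
$$
The sets $Z_t$ for $t=2^jbM_p$, $1\leq j\leq n$, are disjoint, so one of them has $\beta_p$-measure at most $1/n$. For a large $n$ depending only on $\eta$, we conclude that
$$
\beta_p\{\max f-f<2^nbM_p\}\geq\tfrac9{10}.
$$
Exchanging $p$ and $q$ gives $\beta_q\{f-\min f<2^nbM_q\}\geq\frac9{10}$.

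If $r_0\leq2^{n+2}b(M_p+M_q)$, there is nothing to prove. Otherwise let $V=\max f-\min f$, and note that $V\geq\int f\,d(\rho_{x_p}-\rho_{x_q})=r_0$. Then
$$
\int f\,d(\beta_p-\beta_q)\geq V-2\Big(\frac{r_0}4+\frac V{10}\Big)\geq\frac3{10}\,r_0.
$$
Since $D(f)=r_0$, we obtain $E(\beta_p-\beta_q)\geq9r_0/100$.
\end{proof}

\section{The lower bound for the Zhang--Kawazumi invariant}\label{sec:lower}

It remains to control the light cylinders. Such a cylinder accounts for little of the resistance that it creates: its modulus is already visible in the resistance between its two ends. In the next lemma it is important that $C_1$ does not depend on $\eta$.

\begin{lem}\label{lem:light}
There is an absolute constant $C_1$ such that, for every $y\in X$,
$$
\sum_{Y_\gamma\ \mathrm{light}}\Big(M_\gamma+\sup_{x\in Y_\gamma}r(x,y)\Big)\leq C_1Q(y)+C_\eta g.
$$
\end{lem}

\begin{proof}
Let $Y_\gamma$ be light. The real form $\alpha=1_{Y_\gamma}ds$ is closed, so $\alpha=\alpha_0+df$ with $\alpha_0$ harmonic. The map $\xi\mapsto\xi+i{*}\xi$ is an isometry from real $1$-forms onto $(1,0)$-forms. It takes harmonic forms onto $\cH$, and it takes $\alpha$ to $\sqrt{M_\gamma}\,a_\gamma$. Hence $\|\alpha_0\|^2=m_\gamma M_\gamma$. Let $\kappa_\pm$ be the uniform measures on the two boundary circles of $Y_\gamma$. Then
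$$
(1-m_\gamma)M_\gamma=D(f)=\langle df,\alpha\rangle=\int f\,d(\kappa_+-\kappa_-),
$$
and therefore $E(\kappa_+-\kappa_-)\geq(1-m_\gamma)M_\gamma\geq M_\gamma/2$.

Let $U_-=\{0<s<1\}$ and $U_+=\{\Lambda_\gamma-1<s<\Lambda_\gamma\}$ be the two ends of the collar. By \eqref{eq:collar}, each has area at least an absolute constant. Take $x_\pm\in U_\pm$. By \eqref{eq:rdist} we have $E(\kappa_\pm-\rho_{x_\pm})\leq C_\eta$. The triangle inequality now gives
$$
M_\gamma\leq6\,r(x_+,x_-)+C_\eta\leq12\big(r(x_+,y)+r(x_-,y)\big)+C_\eta.
$$
For $x\in Y_\gamma$, \eqref{eq:rdist} also gives
$$
r(x,y)\leq2r(x_+,y)+2r(x,x_+)\leq2r(x_+,y)+CM_\gamma+C_\eta.
$$
We average over $x_\pm\in U_\pm$ and sum over $\gamma$. The lemma follows because the sets $U_\pm$ of all the collars are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Wilms \cite[Theorem 1.1]{W17} (see also \cite[\S1]{W21}) proved that $\delta^+=2\varphi+12I$, where
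$$
I=\log\int\|\theta\|^2-\int\log\|\theta\|^2
$$
and the integrals are taken for the Haar probability measure on the Jacobian. Jensen's inequality gives $I\geq0$, so $2\varphi\leq\delta^+$. In view of Proposition \ref{prop:upper}, it remains to prove that $\Xi(X)\leq C\varphi(X)$.

Fix $\eta\leq1/40$ with $\eta(1+2C_1)\leq1/(16\pi)$. From now on $C_\eta$ is an absolute constant. Let $q$ be a site that minimizes $M_q+E(\beta_q-\mu)$, and put $y=x_q$. By Proposition \ref{prop:conc}, the triangle inequality and the choice of $q$, every site $p$ satisfies
$$
r(x_p,y)\leq C\big(M_p+E(\beta_p-\mu)\big).
$$
By \eqref{eq:rdist} and \eqref{eq:site}, the same bound holds for $r(x,y)$ at every $x\in Y_p^+$. Lemma \ref{lem:local} and \eqref{eq:site} then give
$$
\sum_pg\int_{Y_p^+}r(x,y)\,d\mu(x)\leq C\varphi(X).
$$

The rest of $X$ lies in $X_0\setminus\Omega$ and in the light cylinders. The first set contributes at most $\eta Q(y)$ to $g\int r(x,y)\,d\mu(x)$. By \eqref{eq:massY} and Lemma \ref{lem:light}, the light cylinders contribute at most $2\eta C_1Q(y)+Cg$. Comparing with Lemma \ref{lem:means}, we obtain
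$$
\frac3{16\pi}Q(y)-Cg\leq g\int r(x,y)\,d\mu(x)\leq\frac1{16\pi}Q(y)+Cg+C\varphi(X).
$$
Since $g\leq C\varphi(X)$ by Lemma \ref{lem:local}, this shows that
\begin{equation}\label{eq:Qphi}
Q(y)\leq C\varphi(X).
\end{equation}

Lemma \ref{lem:means} now gives $S(X)\leq C\varphi(X)$. Finally, $L(X)\leq\sum_\gamma M_\gamma+Cg$. In this sum the heavy cylinders are bounded by Lemma \ref{lem:local}, and the light ones by Lemma \ref{lem:light} and \eqref{eq:Qphi}.
\end{proof}

\section{The height inequality}\label{sec:height}

Choose a number field $k$, of degree $d$, over which $\cC$ is defined and has semistable reduction. For a finite place $v$ with residue field of cardinality $Nv$, let $\delta_v$ be the total length of the reduction graph. Let $\epsilon_v\geq0$ and $\varphi_v$ be Zhang's invariants of this graph \cite{Z93,Z10}. For an embedding $\sigma:k\to\mathbb C$, let $X_\sigma$ be the corresponding Riemann surface. We use three known results.

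First, the arithmetic Noether formula \cite{Fal,MB} and Zhang's comparison of the Arakelov and admissible self-intersections \cite{Z93} give
$$
12\,d\,h_{\Fal}=d\,\omega^2+\sum_v(\delta_v+\epsilon_v)\log Nv+\sum_\sigma\delta(X_\sigma)-4gd\log2\pi.
$$
Since $4\log2\pi+2\log(2\pi^4)=6\log(2\pi^2)$, this is the identity
\begin{equation}\label{eq:noether}
12\,h^+=\omega^2+\frac1d\Big(\sum_v(\delta_v+\epsilon_v)\log Nv+\sum_\sigma\delta^+(X_\sigma)\Big).
\end{equation}

Second, Wilms \cite{W22}, improving on de Jong \cite{dJ18}, proved that
\begin{equation}\label{eq:wilms}
\omega^2\geq\frac{g-1}{2g+1}\,\Phi,\qquad\text{where}\quad\Phi=\frac1d\Big(\sum_v\varphi_v\log Nv+\sum_\sigma\varphi(X_\sigma)\Big).
\end{equation}

Third, Cinkir \cite[Theorem 2.11]{Cin} proved that $\varphi_v\geq\delta_v/76$. His formulas for $\epsilon_v$ and $\varphi_v$ in terms of the tau constant $\tau_v\geq0$ of the graph \cite[\S4]{Cin} give $\delta_v+\epsilon_v=2\varphi_v+\frac32\delta_v-6\tau_v$. Hence
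\begin{equation}\label{eq:cinkir}
\delta_v+\epsilon_v\leq116\,\varphi_v.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:height}]
All terms in the parentheses in \eqref{eq:noether} are nonnegative, so $\omega^2\leq12h^+$. By \eqref{eq:cinkir} at the finite places and Theorem \ref{thm:main} at the infinite places, we have $12h^+\leq\omega^2+C\Phi$. Theorem \ref{thm:main} also gives $\Phi\geq cg$. By \eqref{eq:wilms} we have $\Phi\leq5\omega^2$, and the lower bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bog}]
We use the quantitative Bogomolov theorem of \cite[\S1.4]{YYZ}. It states that, for $0\leq t<1/(8g)$, the number of points $P\in\cC(\overline{\mathbb Q})$ with $\hat h(P-\alpha)\leq t\,\omega^2(\cC)$ is less than
$$
\frac{3.2\cdot10^{11}g^{17/3}}{1-8gt}\Big(1+10^{-6}\log\frac1{1-8gt}\Big).
$$
Take $t=1/(16g)$ and apply Theorem \ref{thm:height}.
\end{proof}

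\section{Applications to explicit surfaces}\label{sec:app}

We finish by evaluating $\Xi(X)$ in terms of a pants decomposition and of the systole.

\begin{proof}[Proof of Corollary \ref{cor:pants}]
Constants in this proof depend on $b_0$. Let $\bar Q=\int Q\,d\nu$. The triangle inequality gives $\bar Q\leq4Q(y)$ for every $y$. So Lemma \ref{lem:means}, \eqref{eq:Qphi} and Theorem \ref{thm:main} show that $\Xi\asymp g+L+\bar Q$. A simple closed geodesic that is not a cuff crosses a cuff, and hence has length at least $c$. Thus $g+L\asymp\sum_e1/\ell_e$.

In each pair of pants $P_u$, choose a point $x_u$ outside the open standard collars of the cuffs. The part of $P_u$ outside these collars has bounded $d_\iota$-diameter. By \eqref{eq:collar} and \eqref{eq:rdist},
$$
\int_{P_u}r(x,x_u)\,dA\leq C\sum_{e\ni u}\frac1{\ell_e}.
$$
All the pants have area $2\pi$, so $\Xi\asymp\sum_e1/\ell_e+g^{-1}\sum_{u,v}r(x_u,x_v)$. It remains to show that $1+r(x_u,x_v)\asymp1+R(u,v)$.

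Given a smooth function $f$, put $h(u)=\int f\,d\rho_{x_u}$. For each edge $e=uv$, join $x_u$ to $x_v$ through the collar of $e$ by a chain of at most $C/\ell_e$ discs $B(x,\iota(x)/2)$. We choose consecutive centers at $d_\iota$-distance at most $1/10$, in such a way that all the chains together have bounded overlap. The Poincar\'e and trace inequalities on these discs, followed by Cauchy--Schwarz, give
$$
\sum_{e=uv}\ell_e\,(h(u)-h(v))^2\leq CD(f).
$$
Hence $r(x_u,x_v)\leq CR(u,v)$ for all $u$ and $v$.

Conversely, let $h$ be a function on the vertices. Let $f$ equal $h(u)$ on $P_u$ outside the collars of half the standard width, and interpolate linearly in the conformal coordinate across these collars. Then $D(f)\leq C\sum_{e=uv}\ell_e(h(u)-h(v))^2$. Since $f=h(u)$ on a disc of definite radius about $x_u$, we also have $|\int f\,d\rho_{x_u}-h(u)|\leq CD(f)^{1/2}$. Hence $R(u,v)\leq C(1+r(x_u,x_v))$.
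\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sys}]
The lower bound is immediate from Theorem \ref{thm:main}. For the upper bound, a $d_\iota$-minimizing path of length $T$ carries at least $cT$ disjoint balls $B(x,\iota(x)/4)$. Each of them contributes at least $c$ to $W$. So the $d_\iota$-diameter of $X$ is at most $CW$. By \eqref{eq:rdist} and Lemma \ref{lem:means},
$$
S(X)\leq CgW\leq Cg\,\big(g+L(X)\big)\leq Cg^2\max(1,\sys(X)^{-1}).
$$

For sharpness, fix $0<\varepsilon\leq1$. Join two one-holed tori by a chain of $g-2$ two-holed tori. Decompose the result into pants, and give every cuff the length $\varepsilon$. The systole is $\varepsilon$ by the collar theorem. The dual graph is a chain with $g-1$ bridges, each of resistance $1/\varepsilon$. Hence $\sum_{u,v}R(u,v)\geq cg^3/\varepsilon$, and Corollary \ref{cor:pants} gives $\varphi(X)\geq cg^2/\varepsilon$.
\end{proof}

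\begin{thebibliography}{99}

\bibitem{Bur} M. Burger, \emph{Small eigenvalues of Riemann surfaces and graphs}, Math. Z. 205 (1990).

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{Cin} Z. Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011).

\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem{DR} J. Dodziuk and B. Randol, \emph{Lower bounds for $\lambda_1$ on a finite-volume hyperbolic manifold}, J. Differential Geom. 24 (1986).

\bibitem{Fal} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem{dJ18} R. de Jong, \emph{N\'eron--Tate heights of cycles on Jacobians}, J. Algebraic Geom. 27 (2018).

\bibitem{dJ19} R. de Jong, \emph{Faltings delta-invariant and semistable degeneration}, J. Differential Geom. 111 (2019).

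\bibitem{JK06} J. Jorgenson and J. Kramer, \emph{Bounds on canonical Green's functions}, Compos. Math. 142 (2006).

\bibitem{JK09} J. Jorgenson and J. Kramer, \emph{Bounds on Faltings's delta function through covers}, Ann. of Math. 170 (2009).

\bibitem{JK14} J. Jorgenson and J. Kramer, \emph{Effective bounds for Faltings's delta function}, arXiv:1312.2614.

\bibitem{Kaw} N. Kawazumi, \emph{Johnson's homomorphisms and the Arakelov--Green function}, arXiv:0801.4218.

\bibitem{Kuh} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{LSW} N. Looper, J. Silverman and R. Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.11593.

\bibitem{McK} H. P. McKean, \emph{Selberg's trace formula as applied to a compact Riemann surface}, Comm. Pure Appl. Math. 25 (1972).

\bibitem{MB} L. Moret-Bailly, \emph{La formule de Noether pour les surfaces arithm\'etiques}, Invent. Math. 98 (1989).

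\bibitem{W17} R. Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. 209 (2017).

\bibitem{W21} R. Wilms, \emph{Degeneration of Riemann theta functions and of the Zhang--Kawazumi invariant with applications to a uniform Bogomolov conjecture}, arXiv:2101.04024.

\bibitem{W22} R. Wilms, \emph{On arithmetic intersection numbers on self-products of curves}, J. Algebraic Geom. 31 (2022).

\bibitem{W26} R. Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem{Yuan} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem{Z93} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).

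\bibitem{Z10} S. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
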